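# The bilinear Hilbert transform and the bilinear maximal function in the full range of exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bilinear maximal function, the bilinear Hilbert transform and its maximal truncation map $L^p\times L^q$ to $L^r$ whenever $1<p,q\le\infty$ and $1/r=1/p+1/q>0$. This removes the restriction $r>2/3$ from the theorems of Lacey–Thiele and Lacey. The proof works in every dimension and gives sparse bounds in the optimal open range. It combines time-frequency analysis with the Kelley–Meka method from additive combinatorics.

## 1. Introduction

Fix $n\ge1$ and $\alpha\in\mathbb R\setminus\{0,1\}$. For functions on $\mathbb R^n$ put
$$\mathcal M(f,g)(x)=\sup_{s>0}s^{-n}\int_{|t|<s}|f(x-\alpha t)g(x-t)|\,dt,$$
$$\mathcal H^*(f,g)(x)=\sup_{0<s<s'<\infty}\Big|\int_{s<|t|<s'}f(x-\alpha t)g(x-t)\frac{t_1\,dt}{|t|^{n+1}}\Big|.$$
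For $n=1$ these are Calderón's bilinear maximal function and the maximal truncation of the bilinear Hilbert transform.

**Previous results.** Let $n=1$, $p,q>1$ and $1/r=1/p+1/q$. Lacey and Thiele [15] proved that the bilinear Hilbert transform maps $L^p\times L^q$ to $L^r$ for $2/3<r<\infty$. Lacey [14] proved the same for $\mathcal M$ and $\mathcal H^*$. After work of Di Plinio and Thiele [11], Di Plinio [10] and Hu [12] recently obtained weak type bounds for the bilinear Hilbert transform at $r=2/3$. Alves and Grafakos [1] showed that restricted weak type $(1,1,1/2)$ fails.

Boundedness for $1/2<r\le2/3$ has remained open; see [1] and [12]. Below $2/3$, the estimates are false for the usual wave packet models and for general multipliers with the same singularity [14, 9].

Carneiro and Moreira [6], who studied $\mathcal M$ on Sobolev spaces, raised the case $n>1$, $r=1$. That case follows from [14] by the method of rotations, which does not apply when $r<1$.

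**Theorem 1.** *Let $n\ge1$, $1<p,q\le\infty$ and $1/r=1/p+1/q>0$. Then*
$$\|\mathcal M(f,g)\|_r+\|\mathcal H^*(f,g)\|_r\lesssim\|f\|_p\|g\|_q .$$

The estimate fails if $p=1$ or $q=1$, as one sees by letting that input tend to a point mass. We deduce Theorem 1 from a sparse bound, stated in its maximal function form. Write $\langle f\rangle_{Q,p}=(|Q|^{-1}\int_Q|f|^p)^{1/p}$.

**Theorem 2.** *Let $1<p_1,p_2,p_3<\infty$ and $\sum1/p_j<2$. For bounded, compactly supported $f_1,f_2,f_3$,*
$$\int\big(\mathcal M(f_1,f_2)+\mathcal H^*(f_1,f_2)\big)|f_3|\lesssim\int\sup_{Q\ni x}\prod_{j=1}^3\langle f_j\rangle_{Q,p_j}\,dx,\tag{1.1}$$
*where the supremum is over cubes.*

Testing on three small balls shows that (1.1) fails if $\sum1/p_j>2$. The sparse bound of Culiuc, Di Plinio and Ou [9] for the bilinear Hilbert transform requires $\sum1/\min(p_j,2)<2$.

**Corollary 3.** *Let $T$ be an invertible measure preserving map of a probability space, and let $a,b$ be distinct nonzero integers. If $f\in L^p$ and $g\in L^q$ with $p,q>1$, then $N^{-1}\sum_{k=1}^Nf(T^{ak}x)g(T^{bk}x)$ converges almost everywhere.*

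This was known for $1/p+1/q<3/2$ by Bourgain [5] and Lacey [14]. It can fail for $p=q=1$ [2].

**The method.** Section 3 gives a time-frequency estimate in terms of the additive energies of two of the inputs. With the trivial bound for the energy, it reaches exactly the exponent $2/3$. Section 4 shows that a set which does not concentrate on Bohr sets has nearly minimal energy. Section 5 proves the desired estimate for two such sets by localizing all three inputs to compatible subsets of Bohr sets. This step uses an exact linear relation between the three points, which general multipliers lack. Section 6 decomposes arbitrary sets into such pieces, at all scales simultaneously.

Section 3 uses the tiles and trees of [15], a Rademacher–Menshov argument in the spirit of [4, 14], and a splitting related to the multi-frequency decomposition of [16]. Section 4 adapts the sifting argument of Kelley and Meka [13] (see also [3]), Croot–Sisask almost-periodicity [8] as developed in [17, 18], and Chang's lemma [7]. We prove all the versions that we need.

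**Notation.** Put $e_\xi(x)=e^{2\pi i\xi\cdot x}$ and $\mu_X=1_X/|X|$. Logarithms written $\log$ have base 2, and $M$ is the uncentered Hardy–Littlewood operator over cubes. Dyadic cubes are written $I=z_I+\ell_I[0,1)^n$. Constants depend only on the dimension, slopes, kernels and exponents. The *additive energy* is
$$E(u)=\|\hat u\|_4^4=\|u*u\|_2^2,\qquad E(X)=E(1_X).$$
We have $E(u)\le E(v)$ if $|u|\le v$. If $X$ lies in a cube of side $\ell$, then $(2\ell)^{-n}|X|^4\le E(X)\le|X|^3$.

## 2. Reduction to a local estimate

A *bump* is a compactly supported function with $|\hat\phi(\zeta)|\le Ce^{-c|\zeta|^{1/2}}$, that is, a test function of Gevrey class 2. Bumps are preserved by products, tensor products, derivatives and invertible affine maps. Smooth cutoffs can be chosen to be bumps.

Fix distinct reals $\alpha_1,\alpha_2,\alpha_3$. Put $y_j=x-\alpha_jt$ and $(\beta_1,\beta_2,\beta_3)=(\alpha_2-\alpha_3,\alpha_3-\alpha_1,\alpha_1-\alpha_2)$. Then $\beta_j\neq0$ and
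$$\beta_1y_1+\beta_2y_2+\beta_3y_3=0.\tag{2.1}$$
Fix a bump $\kappa(x,t)$ on whose support every $y_j$ lies in $[\frac14,\frac34]^n$, and put
$$\Lambda(u_1,u_2,u_3)=\iint u_1(y_1)u_2(y_2)u_3(y_3)\kappa(x,t)\,dx\,dt .$$
We assume that *$\Lambda$ vanishes whenever two of its arguments are constant*. Define $\Lambda_I$ in the same way with the kernel $\kappa_I(x,t)=\ell_I^{-n}\kappa((x-z_I)/\ell_I,t/\ell_I)$.

A *stopped function* is a function $f$ together with a measurable $\tau:\mathbb R^n\to[0,\infty]$. We put
$$f_I=f\,1_I\,1_{\{\tau\le\ell_I\}}.$$
For three stopped functions, each with its own $\tau$, write $\Lambda_I(\vec f)=\Lambda_I(f_{1,I},f_{2,I},f_{3,I})$. Throughout, $\mathcal Q$ is a finite family of dyadic cubes.

**Theorem 4.** *Let $f_1,f_2,f_3$ be stopped functions with $|f_j|\le1_{F_j}$. Suppose that $0<a_j\le1$ and $|F_j\cap I|\le a_j|I|$ for $j=1,2$ and all $I\in\mathcal Q$. Then*
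$$\sum_{I\in\mathcal Q}|\Lambda_I(\vec f)|\lesssim a_1a_2\log^C\Big(\frac2{a_1a_2}\Big)\Big|\bigcup\mathcal Q\Big|.$$

By symmetry the same holds for any pair of indices. We first deduce the other results from Theorem 4.

*Proof of Theorem 2.* **Step 1.** We claim that $\sum_{\mathcal Q}|\Lambda_I(\vec f)|$ is bounded by a constant times the right side of (1.1), for any choice of the $\tau_j$.

Select the maximal cubes of $\mathcal Q$. Inside a selected cube $Q$, select the maximal $I\in\mathcal Q$ with $\langle f_j\rangle_{I,p_j}>6\langle f_j\rangle_{Q,p_j}$ for some $j$, and iterate. These cubes cover at most half of $Q$. It therefore suffices to bound the sum over the cubes whose smallest selected ancestor is $Q$ by $C|Q|\prod\langle f_j\rangle_{Q,p_j}$.

Normalize $\langle f_j\rangle_{Q,p_j}=1/6$. Split $f_j$ according to the sets $\{|f_j|\le1\}$, indexed by $u_j=0$, and $\{2^{u_j-1}<|f_j|\le2^{u_j}\}$ for $u_j\ge1$. These sets have density $O(2^{-p_ju_j})$ in the cubes concerned.

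Choose $\delta>0$ so that the numbers $(1+\delta)/p_j$ are at most 1 and have sum at most 2. Then the two largest of the numbers $p_ju_j$ have sum at least $(1+\delta)|u|$, where $|u|=\sum u_j$. Theorem 4 for those two indices bounds the term indexed by $u$ by $C2^{-\delta|u|}(1+|u|)^C|Q|$. Summing proves the claim.

**Step 2.** Take $(\alpha_1,\alpha_2,\alpha_3)=(\alpha,1,0)$. Let $\psi=\partial_{i_1}\partial_{i_2}\partial_{i_3}\Psi$, where $\Psi$ is a bump supported sufficiently near 0. Put $\psi_s=s^{-n}\psi(\cdot/s)$ and
$$H_s(x)=\int f_1(x-\alpha t)f_2(x-t)\psi_s(t)\,dt.$$
Choose a bump $\chi$ of integral 1 supported in $[\frac38,\frac58]^n$, and let
$$\kappa=\prod_{j=1}^3(\partial_{t_{i_j}}+\alpha_j\partial_{x_{i_j}})\,[\chi(x)\Psi(t)].$$
The $j$th factor annihilates functions of $y_j$, so $\Lambda$ has the required cancellation. Also $\int\kappa\,dx=\psi$.

Translate the dyadic grid by a uniformly random vector in $[0,2^{k_1})^n$. For $k\le k_1$, the expectation of $\sum_{\ell_I=2^k}\kappa_I(x,t)$ is $\psi_{2^k}(t)$. We apply Step 1 in each grid, using $\tau_3$ to linearize the lower truncation. By monotone convergence, (1.1) holds with the operator
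$$\sup_{k_0\le k_1}\Big|\sum_{k=k_0}^{k_1}H_{s2^k}\Big|\tag{2.2}$$
on the left when $s=1$. By dilation it holds uniformly in $s>0$. It also holds for finite sums of such kernels $\psi$.

**Step 3.** Let $\phi\ge0$ be a radial bump with small support and $\phi(0)>0$. Put $\psi=4\phi-5\phi_2+\phi_4$. Then $\hat\psi$ is radial and vanishes to fourth order at 0. By Paley–Wiener, $\psi=\Delta^2\Psi$ for a bump $\Psi$ with small support.

For $f_1,f_2\ge0$, let $A_k$ be the bilinear average with kernel $\phi_{2^k}$. Then $\sum_{k\ge k_0}H_{2^k}=4A_{k_0}-A_{k_0+1}$. Hence $3\sup_kA_k$ is at most (2.2), which proves (1.1) for $\mathcal M$.

Next take $\psi=\partial_1\Delta\Psi$, with $\Psi\ne0$ radial and $\hat\Psi\ge0$. Then $\int_0^\infty\psi_s(t)\,ds/s=c\,t_1/|t|^{n+1}$, and taking Fourier transforms shows that $c\neq0$. The kernel $\int_{s_0}^\infty\psi_s\,ds/s$ agrees with this one for $|t|\ge s_0$ and is $O(s_0^{-n})$ everywhere. So $\mathcal H^*$ is dominated by $\mathcal M$ plus the integral of (2.2) over $1\le s\le2$. ∎

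*Proof of Theorem 1.* First let $f,g$ be bounded, compactly supported and nonzero. If $r>1$, take $p_1,p_2,p_3$ below and sufficiently close to $p,q,r'$. Then use (1.1), Hölder's inequality and the maximal theorem.

If $r\le1$, take $1<p_1<p$, $1<p_2<q$ and $p_3$ large. Put $m(x)=\sup_{Q\ni x}\langle f\rangle_{Q,p_1}\langle g\rangle_{Q,p_2}$. By monotone convergence we may take $f_3=m^{r-1}$ in (1.1), and then the integrand on the right is at most $m^r$. Thus $G=\mathcal M(f,g)+\mathcal H^*(f,g)$ satisfies
$$\int G^r\le\Big(\int Gm^{r-1}\Big)^r\Big(\int m^r\Big)^{1-r}\lesssim\int m^r\lesssim\|f\|_p^r\|g\|_q^r.$$

For general $f,g$, monotone convergence gives the bound for $\mathcal M$. The truncated integrals therefore converge absolutely almost everywhere, and Fatou's lemma gives the bound for $\mathcal H^*$. ∎

*Proof of Corollary 3.* Apply Theorem 1 with $n=1$ and $\alpha=a/b$ to functions constant on the intervals $[k-\frac12,k+\frac12)$. This gives the maximal inequality on $\mathbb Z$, and Calderón's transference gives it for $T$. Convergence for bounded $f,g$ is Bourgain's theorem [5]. The general case follows by density. ∎

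## 3. A time-frequency estimate in terms of additive energy

A stopped function $f$ has *type $(\theta,m)$ on $\mathcal Q$* if, for all $I\in\mathcal Q$,
$$|\{f\ne0\}\cap I|\le m|I|\quad\text{and}\quad E(X)\le\theta^4|I||X|^2\ \text{ for all }X\subset\{f_I\ne0\}.$$
The first condition always holds with $m=1$, and the second with $\theta=1$.

**Proposition 5.** *Let $K\ge1$ be an integer and let $f_1,f_2,f_3$ be stopped functions bounded by 1. For $j=1,2$, suppose that $f_j$ has type $(\theta_j,m_j)$ on $\mathcal Q$, with $\theta_j,m_j\ge2^{-K}$. Put $O=\bigcup\mathcal Q$. Then*
$$\sum_{I\in\mathcal Q}|\Lambda_I(\vec f)|\lesssim K^C\theta_1\theta_2\,(m_1m_2|O|)^{1/2}\big(\|f_3\|_2^2+2^{-K}|O|\big)^{1/2}.$$

### 3.1. Tiles

A *tile* is a pair $P=(I_P,\xi_P)$, where $I_P$ is a dyadic cube of side $\ell_P$ and $\xi_P\in\ell_P^{-1}\mathbb Z^n$. Put $\|\phi\|_*=\sup_\zeta|\hat\phi(\zeta)|e^{|\zeta|^{1/3}}$. A *$j$-packet* for $P$ is a function
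$$\phi_P(y)=e_{\beta_j\xi_P}(y)\,\phi\big((y-z_{I_P})/\ell_P\big),\qquad\operatorname{supp}\phi\subset(0,1)^n,\quad\|\phi\|_*\le1 .$$
It is *cancellative at $\eta$* if $\int\phi_Pe_{-\beta_j\eta}=0$.

Let $s_j(P)$ be the supremum of $|I_P|^{-1}|\int f_{j,I_P}\phi_P|$ over all $j$-packets. Let $d_j(P,\eta)\le s_j(P)$ be the supremum over those cancellative at $\eta$.

**Lemma 6.** *One can write $\Lambda_I(\vec f)=\sum_{I_P=I}\Lambda_P$ so that, for every $\eta$,*
$$|\Lambda_P|\lesssim|I_P|\,(s_1d_2d_3+d_1s_2d_3+d_1d_2s_3),\qquad s_j=s_j(P),\quad d_j=d_j(P,\eta).$$

*Proof.* Rescale $I$ to the unit cube. Take a bump $\varphi$ supported very near 0, with $\varphi(0)=|\beta_1|^n$. By Poisson summation, $u=\sum_{\xi\in\mathbb Z^n}u*(\varphi e_{-\beta_1\xi})$ in $L^2$. This decomposes $\Lambda$ into forms which, by (2.1), satisfy
$$\Lambda(u_1*(\varphi e_{-\beta_1\xi}),u_2,u_3)=\int_{\mathbb R^{3n}}k(y)\prod_j(u_je_{\beta_j\xi})(y_j)\,dy .$$
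Here $k$ is a fixed bump supported in $(0,1)^{3n}$, obtained from $\kappa\otimes\varphi$ by a linear change of variables.

Expand $k$ in a Fourier series and multiply by a cutoff $\chi^{\otimes3}$. Since $\|\chi e_l\|_*\lesssim e^{|l|^{1/3}}$, we obtain $k=\sum_lc_l\,\phi_{l,1}\otimes\phi_{l,2}\otimes\phi_{l,3}$ with $\sum|c_l|\lesssim1$. Each factor is supported in $(0,1)^n$ and has norm at most 1.

Let $\vartheta=\eta-\xi$, and fix a bump $\chi_0$ of integral 1 in $(0,1)^n$. The projections $\Pi_j\phi=\hat\phi(\beta_j\vartheta)\chi_0e_{\beta_j\vartheta}$ are bounded for $\|\cdot\|_*$, uniformly in $\vartheta$. Let $\Pi_j$ act in the variable $y_j$.

By (2.1), $\Lambda$ vanishes when its $i$th and $j$th arguments are $e_{-\beta_i\vartheta}$ and $e_{-\beta_j\vartheta}$, $i\ne j$. Convolution with $\varphi$ sends an exponential to a multiple of itself. Hence $\Pi_i\Pi_jk=0$ for $i\neq j$. In the expansion of $k=\prod_j(\Pi_j+(1-\Pi_j))k$, every surviving term therefore has at least two cancellative factors. ∎

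### 3.2. Orthogonality

Let $N\ge2^{10}$ and $R=(\log N)^4$. A *top* is a pair $T=(J_T,\eta_T)$ consisting of a dyadic cube and a frequency. It *covers* $P$ if $I_P\subset J_T$ and $\ell_P|\xi_P-\eta_T|\le R$.

An *$N$-forest* consists of finitely many tops with $\mathfrak n:=\sum_T1_{J_T}\le3N$, and finitely many tiles, each assigned to one top $T(P)$ that covers it. Its *weight* is $W=\sum|J_T|$. A tile $P$ of the forest is *colliding* if some top $T$ satisfies
$$I_P\subset J_T,\qquad N^{-1}\le\ell_P|\eta_T-\eta_{T(P)}|\le N.$$

Fix $j$. A *good system* is a family $(\phi_P)$ of $j$-packets of one of two kinds.

1. The tiles of an $N$-forest are its tops, each is assigned to itself, and none covers another. The packets are arbitrary.
2. $P$ ranges over the non-colliding tiles of an $N$-forest, and $\phi_P$ is cancellative at $\eta_{T(P)}$.

In the next two proofs $\beta_j$ affects only constants, and we omit it from the notation.

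**Lemma 7.** *The colliding tiles of an $N$-forest satisfy $\sum|I_P|\lesssim R^CW$. For a good system, $v=\sum c_P\phi_P$ and $G=(\sum|c_P|^21_{I_P})^{1/2}$ satisfy*
$$\|v\|_2\lesssim R^C\|G\|_2,\qquad\|v\|_4\lesssim R^CN\|G\|_4.$$

*Proof. Colliding tiles.* Fix $x$ and take a minimal spanning tree of the set $\{\eta_T:x\in J_T\}$. Let $P$ be colliding, with $x\in I_P$. The path joining the two frequencies in the definition has fewer than $3N$ edges. By minimality each has length at most $N/\ell_P$. Some edge has length at least $1/(3N^2\ell_P)$, and the first such edge starts within $1/\ell_P$ of $\eta_{T(P)}$. Charge $P$ to that edge.

An edge is charged at $O(\log N)$ scales, by $O(R^n)$ tiles at each. So $O(R^C\mathfrak n(x))$ colliding tiles lie over $x$. Now integrate in $x$.

*Systems of the first kind.* The $L^4$ bound is trivial. If $P\ne P'$ and $I_{P'}\subset I_P$, Plancherel's theorem gives
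$$\Big|\int\phi_P\overline{\phi_{P'}}\Big|\lesssim|I_{P'}|e^{-cR^{1/3}}\lesssim|I_{P'}|/N.$$
Since $\mathfrak n\le3N$, the $L^2$ bound follows.

*Systems of the second kind.* Put $\tilde\phi_P=e_{-\eta_{T(P)}}\phi_P$. This function is supported in $I_P$, has mean zero, and has Lipschitz constant $O(R/\ell_P)$. Let $v_T=\sum_{T(P)=T}c_P\tilde\phi_P$, and let $G_T$ be the corresponding square function. The dyadic martingale difference of $\tilde\phi_P$ at depth $i\ge0$ below $I_P$ is $O(R2^{-i})1_{I_P}$. The martingale square function inequality, applied for each $i$, gives
$$\|v_T\|_p\lesssim R^C\|G_T\|_p\qquad(p=2,4).\tag{3.1}$$
The $L^4$ bound follows from $|v|^4\le(3N)^3\sum|v_T|^4$.

For the $L^2$ bound, expand $\|v\|_2^2$. Consider tiles $P,P'$ with cubes $I\supset I'$, sides $\ell,\ell'$ and top frequencies $\eta,\eta'$. Put $\delta=\ell'|\eta-\eta'|$. Since $P'$ is not colliding, $\delta\notin[1/N,N]$. Write $[u]_{I'}$ for the mean of $u$ on $I'$. Subtracting the mean, and integrating by parts when $\delta>1$, gives
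$$\int\phi_P\overline{\phi_{P'}}=[\tilde\phi_P]_{I'}\int e_\eta\overline{\phi_{P'}}+O\big(R^2|I'|\,w_{PP'}\big),\qquad w_{PP'}=\frac{\ell'}\ell\min(1,\delta^{-1}).$$

Fix a point and one of the two tiles, and sum $w_{PP'}$ over the choices of the other tile over that point.

- Pairs with $\delta>N$ or $\ell>N\ell'$ contribute $O(R^n)$, since there are $O(NR^n)$ choices at each scale.
- For the other pairs $\ell|\eta-\eta'|<1$, so there are $O(R^n)$ choices at each scale. They also contribute $O(R^n)$.

By Schur's test at each point, the error terms total $O(R^C\|G\|_2^2)$.

The main term vanishes if $I=I'$. Summing $c_P[\tilde\phi_P]_{I'}$ over the tiles assigned to $T$ gives $[v_T]_{I'}$. Moreover $|\int e_\eta\overline{\phi_{P'}}|\lesssim R|I'|\min(\delta,\delta^{-1})$. For two fixed tops, the sum of $\min(\delta,\delta^{-1})$ over the permitted scales $\ell'$ is $O(1/N)$. So the main terms total at most
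$$\frac{CR^C}N\int\Big(\sum_T1_{J_T}Mv_T\Big)\Big(\sum_{T'}G_{T'}\Big)\lesssim R^C\|G\|_2^2,$$
by Cauchy–Schwarz, $\mathfrak n\le3N$ and (3.1). ∎

**Lemma 8.** *Suppose that the unit cube $I_0$ belongs to $\mathcal Q$ and contains all its cubes. Let $(\phi_P)$ be a good system, from a forest of weight $W$ with all $I_P,J_T\in\mathcal Q$. For a stopped function with $|f|\le1_{I_0}$,*
$$\sum_P|I_P|^{-1}\Big|\int f_{I_P}\phi_P\Big|^2\lesssim R^C\big(\|f\|_2^2+N^{-2}\big).$$
*If $f$ has type $(\theta,m)$ on $\mathcal Q$, then $\|f\|_2^2$ may be replaced by $\theta^2mW^{1/2}$.*

*Proof.* By duality it suffices to estimate $\Sigma=\sum c_P\int f_{I_P}\phi_P$ when $\sum|c_P|^2|I_P|=1$. Discard the tiles with $c_P=0$, and put
$$t^-(I)=\sum_{I_P\supsetneq I}|c_P|^2,\qquad t^+(I)=\sum_{I_P\supseteq I}|c_P|^2,\qquad t(y)=\sum_{I_P\ni y,\ \ell_P\ge\tau(y)}|c_P|^2 .$$
Then $\int t\le1$. For $y\in I_P$, the three conditions $\tau(y)\le\ell_P$, $t^-(I_P)<t(y)$ and $t^+(I_P)\le t(y)$ are equivalent.

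Let $\omega$ range over the left halves of dyadic intervals in $[0,\infty)$, and let $\omega^+$ be the corresponding right half. If $0\le a<b$, exactly one $\omega$ has $a\in\omega$ and $b\in\omega^+$. Let $\mathcal P_\omega$ be the set of tiles with $t^-(I_P)\in\omega$ and $t^+(I_P)\in\omega\cup\omega^+$. Then
$$\Sigma=\sum_{i\in\mathbb Z}\Sigma_i,\qquad\Sigma_i=\sum_{|\omega|=2^i}\int u_\omega v_\omega,\qquad u_\omega=f1_{\{t\in\omega^+\}},\qquad v_\omega=\sum_{P\in\mathcal P_\omega}c_P\phi_P .$$

For fixed $i$, the $\mathcal P_\omega$ are disjoint, and the $u_\omega$ have disjoint supports in $\{t\ge2^i\}$. Also $\sum_{\mathcal P_\omega}|c_P|^21_{I_P}\le2^{i+1}$ by telescoping. Hölder's inequality and the two bounds of Lemma 7 give
$$|\Sigma_i|\lesssim R^C\min\big(\|f\|_2,\ 2^{-i/2},\ N2^{i/4}\big).$$
The terms with $|i|>8\log N$ total $O(R^C/N)$, and the first assertion follows.

For the second assertion we claim that, for each $\omega$,
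$$\sum_{P\in\mathcal P_\omega}|I_P|^{-1}\Big|\int u_\omega\phi_P\Big|^2\lesssim R^C\theta^2\int_{\{u_\omega\ne0\}}\mathfrak n^{1/2}.\tag{3.2}$$
This suffices. With $F=\{f\ne0\}$, it gives
$$|\Sigma_i|^2\lesssim R^C\theta^2|F|^{1/2}\Big(\sum_T|F\cap J_T|\Big)^{1/2}\le R^C\theta^2mW^{1/2}.$$

To prove (3.2), let $J$ range over those cubes among the $I_P$ for which $t^-(J)<\sup\omega\le t^+(J)$. They are disjoint and cover $\{u_\omega\ne0\}$. No cube of a tile in $\mathcal P_\omega$ lies strictly inside one of them. The set $X_J=J\cap\{u_\omega\ne0\}$ is contained in $\{f_J\ne0\}$. Put
$$n_J=\#\{T:J\subset J_T\},\qquad U_J^2=\theta^2|X_J|/|J|,\qquad\sigma_J=U_Jn_J^{-1/4}.$$
We split $u_\omega1_J=u_J'+u_J''$, with both terms supported in $J$, so that
$$\|u_J'\|_2^2\le n_J\sigma_J^2|J|,\qquad\|\widehat{u_J''}\|_\infty\lesssim R^C\sigma_J|J|.\tag{3.3}$$
To do so, rescale $J$ to the unit cube and let $u=u_\omega1_J$, so that $\|\hat u\|_4\le U_J$. Take $u_J'=1_J(\hat u1_{\{|\hat u|>\sigma_J\}})^\vee$. The first bound follows from Plancherel. For the second, take $p=\log N$ and use
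$$\|\widehat{u_J''}\|_\infty\le\|\widehat{1_J}\|_{p'}\,\sigma_J^{1-4/p}U_J^{4/p}\lesssim p^n\sigma_J.$$

Since $\sum_Jn_J\sigma_J^2|J|\le\theta^2\int_{\{u_\omega\neq0\}}\mathfrak n^{1/2}$, the dual of the $L^2$ bound in Lemma 7 handles $\sum u'_J$. For $u''=\sum u_J''$, it is enough to show that each top $T$ satisfies
$$\sum_{P\in\mathcal P_\omega,\ T(P)=T}|I_P|^{-1}\Big|\int u''\phi_P\Big|^2\lesssim R^C\sum_{J\subset J_T}\sigma_J^2|J|.\tag{3.4}$$
For a system of the first kind, this follows from (3.3), $\|\hat\phi_P\|_1\lesssim1$ and Cauchy–Schwarz.

For the second kind, write $e_{\eta_T}u_J''=g_J1_J+b_J$, with $g_J$ constant and $\int b_J=0$. Then $|g_J|\lesssim R^C\sigma_J$, so the dual of (3.1) handles $\sum_{J\subset J_T}g_J1_J$. Bernstein's inequality gives $|\hat b_J(\zeta)|\lesssim R^C\sigma_J|J|\ell_J|\zeta|$. Therefore
$$|I_P|^{-1}\Big|\sum_{J\subset I_P}\int b_J\tilde\phi_P\Big|^2\lesssim R^C\sum_{J\subset I_P}\sigma_J^2|J|(\ell_J/\ell_P)^2.$$
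Summing over $P$ proves (3.4). ∎

### 3.3. Proof of Proposition 5

By scaling and Cauchy–Schwarz over the maximal cubes, we may assume that $O=I_0\in\mathcal Q$ is the unit cube and that the $f_j$ are supported in it. We may also assume $\theta_j,m_j\le1$. Put
$$U_j=\theta_jm_j^{1/2}\ \ (j=1,2),\qquad U_3=\max(\|f_3\|_2,2^{-K}),\qquad U=U_1U_2U_3\ge2^{-5K}.$$
We must show that $\sum_{\mathcal P}|\Lambda_P|\lesssim K^CU$ for every finite set $\mathcal P$ of tiles with cubes in $\mathcal Q$.

For integers $k\ge-8K$, put $N_k=2^{10K+2|k|}$, $R_k=(\log N_k)^4$, and
$$\gamma_{j,k}=\min(U_j2^{-k/4},2^{-k/2})\ \ (j=1,2),\qquad\gamma_{3,k}=U_32^{-k/2}.$$
Since $N_k^{-2}\le2^k\gamma_{j,k}^2$, Lemma 8 gives, for good systems with $N=N_k$,
$$\sum_P|I_P|^{-1}\Big|\int f_{j,I_P}\phi_P\Big|^2\lesssim R_k^C\gamma_{j,k}^2\max(2^k,W).\tag{3.5}$$

**Selection.** Let $C_1$ be a large constant. Call $P\in\mathcal P$ *$(j,k)$-large* if $s_j(P)>R_k^{C_1}\gamma_{j,k}$. No tile is large for $k=-8K$.

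For each $j,k$, go through the $(j,k)$-large tiles in order of decreasing side. Select $P$ unless a selected tile covers it, or $I_P$ is already contained in the cubes of $N_k$ selected tiles. Packets witnessing that the selected tiles are large form a good system of the first kind. If $C_1$ is large enough, (3.5) forces its weight to be at most $2^k$.

Let $\Omega$ be the set of points which, for some $j,k$, lie in the cubes of $N_k$ tiles selected for $(j,k)$. Then
$$|\Omega|\le3\sum_k2^k/N_k\le2^{-5K}.$$

**Tiles with $I_P\not\subset\Omega$.** If $\Lambda_P\ne0$, let the *level* of $P$ be the least $k$ for which $P$ is $(j,k)$-large for some $j$. The tiles of level $k$ satisfy $s_j(P)\lesssim R_k^C\gamma_{j,k}$ for all three $j$. They form an $N_k$-forest of weight at most $3\cdot2^k$, whose tops are the tiles selected for this $k$.

Apply Lemma 6 with $\eta=\eta_{T(P)}$. For colliding tiles use $d_j\le s_j$ and Lemma 7. For the others use Cauchy–Schwarz and the bound $\sum|I_P|d_j^2\lesssim R_k^C2^k\gamma_{j,k}^2$ from (3.5). Level $k$ then contributes at most
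$$CR_k^C2^k\gamma_{1,k}\gamma_{2,k}\gamma_{3,k}\le CR_k^C\min(U,2^{-k/2}).$$
The sum over $k$ is $O(K^CU)$.

**Tiles with $I_P\subset\Omega$.** Let $A_q$ be the best constant in $\sum|\Lambda_P|\le A_q|\bigcup I_P|$, over all sets of at most $q$ tiles and all stopped functions bounded by 1. It is finite. For $\#\mathcal P\le q$ we have proved
$$\sum_{P\in\mathcal P}|\Lambda_P|\le CK^CU+2^{-5K}A_q.\tag{3.6}$$
We may apply (3.6) with $K=\theta_j=m_j=1$ to any stopped functions bounded by 1, in each maximal cube of any set of at most $q$ tiles. This gives $A_q\le C+A_q/32$, so $A_q\lesssim1$. Since $2^{-5K}\le U$, (3.6) completes the proof. ∎

## 4. Spread sets have small energy

From now on $L$ is a sufficiently large integer, and $\varepsilon=L^{-22}$.

A *datum* is a pair $\mathfrak b=(\Gamma,\rho)$, with $\Gamma\subset\mathbb R^n$ finite and $0<\rho\le\frac14$. Its *complexity* is $\#\Gamma+\log(1/\rho)$. A *$D$-refinement* of $\mathfrak b$ is a datum $(\Gamma',\rho')$ with $\Gamma'\supset\Gamma$ and $\rho'\le\rho$, whose complexity is larger by at most $D$. All data below have complexity at most $L^{10}$.

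Writing $\|\cdot\|$ for the distance to $\mathbb Z$, define the Bohr set
$$B(\mathfrak b,\ell)=\{x:\ |x|_\infty<\ell,\ \|\xi\cdot x\|<\rho\text{ for all }\xi\in\Gamma\}.$$
Dividing $\mathbb R/\mathbb Z$ into at most $2/\rho$ arcs and pigeonholing gives a set $S\subset[0,\ell)^n$ with
$$S-S\subset B(\mathfrak b,\ell),\qquad|B(\mathfrak b,\ell)|\ge|S|\ge2^{-L^{20}}\ell^n.\tag{4.1}$$

We also use the usual regularization of radii, an idea of Bourgain. Let $g$ be positive and nondecreasing, with $g(\rho)\le2^{L^{21}}g(\rho/2)$. By pigeonholing, some integer multiple $\varrho$ of $\varepsilon\rho$ satisfies
$$\rho/2\le\varrho\le\rho-\varepsilon\rho,\qquad g(\varrho+\varepsilon\rho)\le\tfrac54g(\varrho).\tag{4.2}$$

A set $X$ is *$(\lambda,D)$-spread for $(\mathfrak b,\ell)$* if
$$|Y|\le\lambda\,|Y+B(\mathfrak b',\ell)|$$
for every measurable $Y\subset X$ and every $D$-refinement $\mathfrak b'$ of $\mathfrak b$. This property passes to subsets. It also passes to $D'$-refinements of $\mathfrak b$, with $D-D'$ in place of $D$.

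**Lemma 9.** *Let $2^{-L}\le\lambda\le1$, and let $\mathfrak b$ have complexity at most $2L^9$. Let $X$ be bounded and $(\lambda,L^5)$-spread for $(\mathfrak b,\ell)$. Then there is a function $w$ with*
$$0\le w\le1_{X+B(\mathfrak b,\ell)},\qquad\|w\|_2^2=|X|,\qquad E(X)\lesssim\lambda^2E(w).$$

*Proof.* Adjoin to $\Gamma$ the $n$ coordinate vectors divided by $2\ell$. Write $B[\varrho]$ for the resulting Bohr set of radius $\varrho$ at scale $\ell$. Its points have $|x|_\infty<2\varrho\ell$. Hence $B[\varrho]+B[\varrho']\subset B[\varrho+\varrho']$ when $\varrho+\varrho'\le\frac12$.

Call $\varrho$ *regular* if $|B[(1+\varepsilon)\varrho]|\le\frac54|B[\varrho]|$. By (4.1) and (4.2), choose regular radii $\rho_0,\dots,\rho_4$ with
$$\rho/2\le\rho_0\le\rho/(1+\varepsilon),\qquad\tfrac12L^{-30}\rho_i\le\rho_{i+1}\le L^{-30}\rho_i.$$
Put $B_i=B[\rho_i]$ and $B_i^+=B[(1+\varepsilon)\rho_i]$. The sum of $B_i$ and $L^7$ copies of $B_{i+1}$ lies in $B_i^+$.

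**Step 1: almost-periodicity.** *Let $X_i\subset B_i$ with $|X_i|\ge2^{-16L}|B_i|$ for $i=1,2$. Let $Y\subset B_1+B_2$, and put*
$$\Phi(x)=\mathbb E_{t\in X_1,\,t'\in X_2}1_Y(x+t'-t).$$
*Then $|\Phi(x)-\Phi(0)|\le\frac14$ on a Bohr set $B'\subset B_4$ given by an $O(L^4)$-refinement.*

Put $g(x)=\mathbb E_{t'\in X_2}1_Y(x+t')$. For a $q$-tuple $\mathbf t$ put $g_{\mathbf t}(x)=q^{-1}\sum_i1_Y(x+t_i)$. For uniformly random $\mathbf t\in X_2^q$, Hoeffding's inequality gives
$$\mathbb E|g_{\mathbf t}(x)-g(x)|^L\le(CL/q)^{L/2},$$
and both functions vanish outside $B_1^+$. Take $q=C_2L^3$, with $C_2$ a large integer. Then at least half of the tuples in $X_2^q$ are *good*, meaning that
$$\|g_{\mathbf t}-g\|_L\le2^{-30}L^{-1}|B_1|^{1/L}.$$

Translating a good tuple by $-(u,\dots,u)$, with $u\in B_3$, leaves it in $(B_2^+)^q$. By averaging, there is a tuple $\mathbf t$ for which
$$Z=\{u\in B_3:\ \mathbf t+(u,\dots,u)\text{ is good}\}$$
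has measure at least $2^{-CL^4}|B_3|$. For $u,u'\in Z$, the triangle inequality and Hölder's inequality give $\|\Phi(\cdot+u-u')-\Phi\|_\infty\le2^{-13}/L$. Thus
$$\Phi_1=\Phi*(\mu_Z*\mu_{-Z})^{*10L}$$
is uniformly within $1/100$ of $\Phi$.

We have $\|\hat\Phi\|_1\le(|Y|/|X_1|)^{1/2}\le2^{9L}$. Outside $\Delta=\{|\hat\mu_Z|\ge\frac12\}$ we have $|\hat\Phi_1|\le2^{-20L}|\hat\Phi|$. By Fourier inversion, it suffices to find $B'$ on which $|e_\xi-1|\le2^{-10L}$ for all $\xi\in\Delta$.

Call a sequence $\xi_1,\dots,\xi_d\in\Delta$ *independent* if $|\hat\mu_{B_4}(\zeta)|\le\frac12$ for every nontrivial combination $\zeta$ of its terms with coefficients $0,\pm1$. Suppose that it is independent and $d\le L^5$. The probability density $\nu=\mu_{B_3^+}*\mu_{B_4}^{*L^5}$ equals $1/|B_3^+|$ on $B_3$, so $\mu_Z\le2^{CL^4}\nu$.

Choose unimodular $c_i$ with $\int\operatorname{Re}(c_ie_{\xi_i})\mu_Z\ge\frac12$, and form the Riesz product
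$$\Pi=\prod_i\big(1+\tfrac14\operatorname{Re}(c_ie_{\xi_i})\big).$$
Independence gives $\int\Pi\nu\le1+2^{d-L^5}\le2$. Jensen's inequality, with $\ln(1+s)\ge s-s^2$ for $|s|\le\frac14$, gives $\int\Pi\mu_Z\ge e^{d/16}$. Hence $d\le CL^4$. Subsequences of independent sequences are independent, so this bound holds for every independent sequence.

Take a maximal independent sequence. Every $\xi\in\Delta$ is a $0,\pm1$ combination of its terms, plus some $\zeta$ with $|\hat\mu_{B_4}(\zeta)|>\frac12$. For $x\in B[\varepsilon\rho_4]$, regularity gives
$$|e_\zeta(x)-1|\le2\|\mu_{B_4}(\cdot+x)-\mu_{B_4}\|_1\le1.$$
If $x\in B[2^{-20L}\rho_4]$, this applies to the first $2^{19L}$ multiples of $x$, so $\|\zeta\cdot x\|\le2^{-19L}$. We obtain $B'$ by adjoining $\xi_1,\dots,\xi_d$ and taking radius $2^{-20L}\rho_4$.

**Step 2: sifting.** Put $w=(1_X*\mu_{B_0^+})^{1/2}$, which has the required support and norm. Put
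$$h(z)=\int1_X(s)1_X(s+z)\,ds,\qquad m(z)=\int w(s)w(s+z)\,ds .$$
Let $t,t'$ be independent and uniform in $B_1,B_2$. We will show that, for every $z$,
$$\mathbb E\,h(z+t'-t)^2\lesssim\lambda^2m(z)^2.\tag{4.3}$$
Integration in $z$ then proves the lemma. Fix $z$ and write $m=m(z)$.

A probability measure $\nu$ on $B_1+B_1$ satisfies $\nu*\mu_{B_0}\le2\mu_{B_0^+}$. For two such measures, averaging over translations by $B_0$ and applying Cauchy–Schwarz gives
$$\int\big[(1_X*\nu)(s)\,(1_X*\nu')(s+z)\big]^{1/2}ds\le2m.\tag{4.4}$$
In particular $h(z+t'-t)\le2m$, so we may assume $m>0$.

Let $V$ be the set where $(1_X*\mu_{B_1})(s)(1_X*\mu_{B_2})(s+z)>\lambda^4$. By (4.4), $|V|\le2m\lambda^{-2}$. Split
$$h(z+t'-t)=\int1_X(s+t)1_X(s+z+t')\,ds=h_1(t,t')+h_2(t,t')$$
into the integrals over $V$ and over its complement. By (4.4), $\mathbb Eh_2\le2\lambda^2m$, so $\mathbb Eh_2^2\le4\lambda^2m^2$.

It remains to bound $\sigma=(\mathbb Eh_1^5)^{1/5}$. We may assume $\sigma>\lambda m$. For $\mathbf s\in V^5$ put
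$$X_1=B_1\cap\bigcap_i(X-s_i),\qquad X_2=B_2\cap\bigcap_i(X-z-s_i).$$
Let $a(\mathbf s)$ be the probability that $(t,t')\in X_1\times X_2$. Let $b(\mathbf s)$ be the probability that this holds and also $h_1(t,t')<\sigma/2$. By Fubini, $\int_{V^5}a=\sigma^5$ and $\int_{V^5}b\le\sigma^5/32$. So some $\mathbf s$ satisfies
$$a(\mathbf s)-16b(\mathbf s)\ge\tfrac12(\sigma/|V|)^5\ge2^{-16L}.$$

Apply Step 1 to these $X_1,X_2$ and to $Y=\{y\in B_1+B_2:h(z+y)\ge\sigma/2\}$. Then $\Phi(0)\ge\frac{15}{16}$, so $\Phi\ge\frac12$ on $B'$. Let $B''$ have the frequencies of $B'$ and a regular radius between a quarter and a half of that of $B'$. Spreadness, applied to the sets $X\cap(x+B'')$ and to the Bohr set with $\varepsilon$ times the radius of $B''$, gives $1_X*\mu_{B''}\le2\lambda$.

Put $\nu_i=\mu_{-X_i}*\mu_{B''}$. Since $B''-B''\subset B'$,
$$\frac\sigma4\le\mathbb E_{t\in X_1,\,t'\in X_2,\,x,x'\in B''}\,h(z+t'-t+x'-x)=\int(1_X*\nu_1)(s)(1_X*\nu_2)(s+z)\,ds.$$
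Both factors are at most $2\lambda$, so (4.4) bounds the last integral by $4\lambda m$. Thus $\sigma\le16\lambda m$, which proves (4.3). ∎

## 5. The estimate for two spread functions

**Proposition 10.** *Let $\mathfrak b=(\Gamma,\rho)$ have complexity at most $L^9$, and let $2^{-L}\le\lambda_1,\lambda_2\le1$. Let $f_1,f_2,f_3$ be stopped functions with $|f_1|\le1_{A_1}$, $|f_2|\le1_{A_2}$ and $|f_3|\le1$. Suppose that for $j=1,2$ and all $I\in\mathcal Q$, the dilated set $\beta_j\{f_{j,I}\ne0\}$ is $(\lambda_j,2L^5)$-spread for $(\mathfrak b,\ell_I)$, and*
$$|A_j\cap I|+\lambda_j\big|\beta_j(A_j\cap I)+B(\mathfrak b,\ell_I)\big|\le b_j|I|.\tag{5.1}$$
*Then $\sum_{I\in\mathcal Q}|\Lambda_I(\vec f)|\lesssim L^Cb_1b_2|\bigcup\mathcal Q|$.*

Localizing the three functions directly to Bohr sets could lose a factor exponential in $\#\Gamma$. We avoid this by using a subset of nearly maximal normalized energy.

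*Proof.* **Choice of the localizing set.** For $\rho/2\le\varrho\le\rho$ define
$$\mathcal E(\varrho,\ell)=\sup\Big\{\frac{E(S)}{\ell^n|S|^2}:\ |S|>0,\ S-S\subset B((\Gamma,\varrho),\ell)\Big\}.$$
By (4.1), $2^{-3L^{20}}\le\mathcal E\le1$. By (4.2), we can partition $\mathcal Q$ into $L^C$ classes, each with fixed numbers $\varrho,\gamma$ such that all its cubes satisfy
$$\gamma\le\mathcal E(\varrho,\ell_I)\le\mathcal E(\varrho+\varepsilon\rho,\ell_I)\le4\gamma.\tag{5.2}$$

It suffices to treat one class inside one of its maximal cubes. Rescale that cube to the unit cube, and intersect the $A_j$ with it. We may assume that they are nonempty, so that $b_j\ge2^{-L-L^{20}}$.

Choose a set $S\ni0$ with
$$S-S\subset B((\Gamma,\varrho),1),\qquad\tfrac12\gamma|S|^2\le E(S)\le4\gamma|S|^2.$$
In particular $|S|\ge\gamma/2$. Keeping the same $\tau_j$, define
$$f_j^z(y)=f_j(y)1_S(\beta_jy-z)\quad(j=1,2),\qquad f_3^z(y)=f_3(y)\frac{(1_S*1_S)(-\beta_3y-z)}{|S|}.$$
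Then $|f_3^z|\le1$ and $\|f_3^z\|_2^2\lesssim\gamma$. The relation (2.1) gives the exact identity
$$\Lambda_I(\vec f)=\frac{|S|}{E(S)}\int_{V_1}\int_{V_2}\Lambda_I\big(f_{1,I}^{z_1},f_{2,I}^{z_2},f_{3,I}^{z_1+z_2}\big)\,dz_2\,dz_1,\tag{5.3}$$
where $V_j=\beta_jA_j+B(\mathfrak b,1)$. Note that $|V_j|\le b_j/\lambda_j$ and $|V_j|\lesssim1$.

**Energy.** We claim that, for $I$ in the class and $X\subset\beta_j\{f^z_{j,I}\ne0\}$,
$$E(X)\lesssim L^C\lambda_j^2\gamma|I||X|^2.\tag{5.4}$$
This is trivial if $|X|\le\lambda_j^2\gamma|I|$. Otherwise, apply Lemma 9 with $\mathfrak b'=(\Gamma,\varepsilon\rho/2)$.

The set $X+B(\mathfrak b',\ell_I)$ is covered by $O(1)$ cubes of side $\ell_I$. Since $X\subset z+S$, its part in each cube has its differences in $B((\Gamma,\varrho+\varepsilon\rho),\ell_I)$. By (5.2), each of its subsets $Y$ satisfies $E(Y)\lesssim\gamma|I||Y|^2$. With $Y_i=\{2^{-i-1}<w\le2^{-i}\}$ we get
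$$E(w)^{1/4}\lesssim(\gamma|I|)^{1/4}\sum_{i\ge0}2^{-i}|Y_i|^{1/2}\lesssim(\gamma|I|)^{1/4}\sum_{i\ge0}\min(|X|^{1/2},2^{-i}|I|^{1/2}).$$
The last sum is $O(L^C|X|^{1/2})$, which proves (5.4).

**Density.** Put $K=L^{22}$, so that $2^{-K}\le\min(\gamma,|S|b_1,|S|b_2)$. For $j=1,2$ let
$$g_j^z(y)=1_{A_j}(y)1_S(\beta_jy-z)+2^{-K}.$$
By (5.1), every cube of the class satisfies
$$\int_{V_j}\int_Ig_j^z(y)\,dy\,dz\lesssim|S|b_j|I|.\tag{5.5}$$

For each of the $O(K)$ powers of two $m\in[2^{-K},2]$, let $\mathcal Q_j(z,m)$ consist of the cubes in the class on which the mean of $g_j^z$ lies in $(m/2,m]$. Let $O_j(z,m)$ be their union. By (5.4), $f_j^z$ has type $(L^C\lambda_j^{1/2}\gamma^{1/4},m)$ on $\mathcal Q_j(z,m)$. Proposition 5 gives
$$\sum_I\big|\Lambda_I(f_{1,I}^{z_1},f_{2,I}^{z_2},f_{3,I}^{z_1+z_2})\big|\lesssim L^C\gamma(\lambda_1\lambda_2)^{1/2}\sum_{m_1,m_2}\big(m_1m_2|O_1(z_1,m_1)\cap O_2(z_2,m_2)|\big)^{1/2}.\tag{5.6}$$

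For fixed $m_1,m_2$ we claim that
$$\int_{V_1}\int_{V_2}m_1m_2|O_1(z_1,m_1)\cap O_2(z_2,m_2)|\,dz_2\,dz_1\lesssim|S|^2b_1b_2.\tag{5.7}$$
Write the intersection as the union of the sets $J_1\cap J_2$, where $J_j$ is a maximal cube of $\mathcal Q_j(z_j,m_j)$. The pairs with $J_1\subset J_2$ contribute at most $2m_2\sum_{J_2}\int_{J_2}g_1^{z_1}$ to the integrand. The cubes $J_2$ do not depend on $z_1$. So by (5.5), integration in $z_1$ gives at most
$$C|S|b_1\,m_2|O_2(z_2,m_2)|\lesssim|S|b_1\int_{[0,1)^n}g_2^{z_2}.$$
Now integrate in $z_2$ and use (5.5) again. The pairs with $J_2\subset J_1$ are symmetric. This proves (5.7).

Finally, combine (5.3), (5.6), Cauchy–Schwarz and (5.7):
$$\sum_I|\Lambda_I(\vec f)|\lesssim\frac{L^C}{\gamma|S|}\,\gamma(\lambda_1\lambda_2)^{1/2}\,(|V_1||V_2|)^{1/2}\,|S|(b_1b_2)^{1/2}\le L^Cb_1b_2.\qquad∎$$

## 6. Decomposition into spread pieces

**Lemma 11.** *Let $\beta\in\{\beta_1,\beta_2\}$, let $J$ be a dyadic cube, and let $F\subset J$ and $0<\ell_0\le\ell_J$. Let $D\ge1$, and let $\mathfrak b$ have complexity at most $L^9-LD$. There is a finite family of pieces $\pi$, each consisting of*

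- *a dyadic cube $I_\pi\subset J$, a set $A_\pi\subset F\cap I_\pi$ and a measurable function $\tau_\pi$,*
- *a level $\lambda_\pi\in[2^{-L},1]$, an $LD$-refinement $\mathfrak b_\pi$ of $\mathfrak b$, and a bounded function $w_\pi$ with $\inf_{I_\pi}w_\pi>0$,*

*with the following properties. Put $A_{\pi,I}=A_\pi\cap I\cap\{\tau_\pi\le\ell_I\}$. For every dyadic $I\subset J$ with $\ell_I\ge\ell_0$, and with $\pi$ ranging over the pieces with $I\subset I_\pi$:*

1. *the sets $A_{\pi,I}$ partition $F\cap I$;*
2. *$\beta A_{\pi,I}$ is $(\lambda_\pi,D)$-spread for $(\mathfrak b_\pi,\ell_I)$;*
3. *$|A_\pi\cap I|+\lambda_\pi|\beta(A_\pi\cap I)+B(\mathfrak b_\pi,\ell_I)|\le|I|\inf_Iw_\pi$.*

*Moreover,*
$$\sum_\pi\int_{I_\pi}w_\pi\lesssim L^C\big(|F|+2^{-L}|J|\big).\tag{6.1}$$

*Proof.* We may assume $F\ne\emptyset$. The root piece has cube $J$, set $F$, level $2^{-L}$ and datum $\mathfrak b$.

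To process a piece $\pi$, go through the dyadic cubes $I\subset I_\pi$ of side at least $\ell_0$ in order of decreasing side, starting with $I_\pi$. Suppose that the remaining part of $A_\pi\cap I$ has a subset $Y$ with
$$|\beta Y|>\lambda_\pi|\beta Y+B(\mathfrak b',\ell_I)|\tag{6.2}$$
for some $D$-refinement $\mathfrak b'$ of $\mathfrak b_\pi$. Then remove $Y$, set $\tau_\pi=2\ell_I$ on it, and create a child piece with cube $I$, set $Y$, level $2\lambda_\pi$ and datum $\mathfrak b'$. Repeat until no such $Y$ remains in $I$. This terminates, since (4.1) bounds $|Y|$ below. Set $\tau_\pi=0$ at all points that are never removed.

Process the children in the same way. A piece of level 1 has no children, so there are at most $L+1$ generations. Property 2 holds by construction. The set $A_\pi\cap I$ is partitioned by $A_{\pi,I}$ and the sets $A_{\pi'}\cap I$, where $\pi'$ runs over the children with $I\subset I_{\pi'}$. Property 1 follows by induction.

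Put
$$\tilde A_\pi=A_\pi+\beta^{-1}B(\mathfrak b_\pi,\ell_{I_\pi}),\qquad h_\pi=1_{A_\pi}+\lambda_\pi1_{\tilde A_\pi},\qquad w_\pi=CMh_\pi.$$
Property 3 holds because $(A_\pi\cap I)+\beta^{-1}B(\mathfrak b_\pi,\ell_I)$ lies in $\tilde A_\pi$ and in a fixed dilate of $I$.

By (4.1), $\|h_\pi\|_1\ge2^{-L^{21}}|I_\pi|$. Since $h_\pi\le2$, the weak type bound for $M$ gives
$$\int_{I_\pi}w_\pi\lesssim\int_0^2\min\big(|I_\pi|,\|h_\pi\|_1/s\big)\,ds\lesssim L^{21}\|h_\pi\|_1.$$
For the root, $\|h_\pi\|_1\lesssim|F|+2^{-L}|J|$. For every other piece, (6.2) gives $\|h_\pi\|_1\le3|A_\pi|$. The sets $A_\pi$ in one generation are disjoint, so (6.1) follows. ∎

*Proof of Theorem 4.* We may assume that $\mathcal Q$ has a single maximal cube $I_0$. Let $\ell_0$ be the smallest side of a cube in $\mathcal Q$. Take $L=L_0+\lceil\log(1/(a_1a_2))\rceil$, where $L_0$ is a large constant integer.

Apply Lemma 11 to $F_1\cap I_0$, with $\beta_1$, the datum $(\emptyset,\frac14)$ and $D=L^7$. For a piece $\pi$ and a power of two $b$, let
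$$\mathcal Q_{\pi,b}=\{I\in\mathcal Q:\ I\subset I_\pi,\ b/2<\inf_Iw_\pi\le b\}.$$
By (6.1),
$$\sum_{\pi,b}b\,\Big|\bigcup\mathcal Q_{\pi,b}\Big|\lesssim\sum_\pi\int_{I_\pi}w_\pi\lesssim L^Ca_1|I_0|.\tag{6.3}$$

Fix $\pi$, $b$ and a maximal cube $J$ of $\mathcal Q_{\pi,b}$. Apply Lemma 11 to $F_2\cap J$, with $\beta_2$, the datum $\mathfrak b_\pi$ and $D=2L^5$. For a resulting piece $\pi'$ and a power of two $b'$, let
$$\mathcal Q'_{\pi',b'}=\{I\in\mathcal Q_{\pi,b}:\ I\subset I_{\pi'},\ b'/2<\inf_Iw_{\pi'}\le b'\}.$$
Since $J\in\mathcal Q$, we have in the same way
$$\sum_{\pi',b'}b'\,\Big|\bigcup\mathcal Q'_{\pi',b'}\Big|\lesssim L^Ca_2|J|.\tag{6.4}$$

Regard $f_11_{A_\pi}$ and $f_21_{A_{\pi'}}$ as functions stopped by $\max(\tau_1,\tau_\pi)$ and $\max(\tau_2,\tau_{\pi'})$. The datum $\mathfrak b_{\pi'}$ is a $2L^6$-refinement of $\mathfrak b_\pi$ and has complexity at most $L^9$. Since $2L^6+2L^5\le L^7$, both functions satisfy the spreadness hypothesis of Proposition 10 for $\mathfrak b_{\pi'}$ on $\mathcal Q'_{\pi',b'}$. Refinement shrinks Bohr sets, so (5.1) holds with constants $b$ and $b'$.

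Apply Proposition 10 and sum over $\pi',b'$, using property 1 and (6.4). This gives
$$\sum_{I\in\mathcal Q_{\pi,b},\ I\subset J}\big|\Lambda_I(f_{1,I}1_{A_{\pi,I}},f_{2,I},f_{3,I})\big|\lesssim L^C\,b\,a_2|J|.$$
Finally, sum over $J,b,\pi$, using property 1 and (6.3). We obtain
$$\sum_{I\in\mathcal Q}|\Lambda_I(\vec f)|\lesssim L^Ca_1a_2|I_0|.$$
This proves Theorem 4, and with it Theorems 1 and 2 and Corollary 3. ∎
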